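\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[sc]{mathpazo}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ent}{Ent}

\title{Learning quantum Hamiltonians from a single copy of the Gibbs state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Known algorithms that provably learn a quantum Hamiltonian from its Gibbs state use many independent copies of the state. For classical Ising models, Dagan, Daskalakis, Dikkala and Kandiros showed that one sample suffices if the model lies in a family of small metric entropy. We prove that the same holds for non-commuting Hamiltonians, on arbitrary bounded-degree interaction graphs and at every constant temperature.

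Our estimator measures each qubit of one copy in a random Pauli basis and minimizes a convex function of the coefficients. Its squared Euclidean error is at most a constant times the metric entropy of the family. For convex families of dimension $k$ on $n$ qubits we also give a polynomial-time quantum algorithm that uses one copy and has squared error $O(k\log n)$. Error $\Omega(k)$ is unavoidable for every linear family. As consequences, the fidelity of two Gibbs states decays exponentially in the squared distance between their Hamiltonians, and one copy of a typical energy eigenstate identifies the Hamiltonian within the family, without any thermalization hypothesis. The proofs rest on a reverse Golden--Thompson inequality and on a method for measuring the same copy repeatedly while accounting for the damage in free energy.
\end{abstract}

\section{Introduction}

A system of $n$ qubits in thermal equilibrium is described by the \emph{Gibbs state}
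\begin{equation}\label{eq:gibbs}
\rho_H=\exp\bigl(-H-F(H)\bigr),\qquad H=\sum_P h_PP,\qquad F(H)=\log\tr e^{-H}.
\end{equation}
Here $P$ ranges over non-identity Pauli strings, and the inverse temperature is absorbed into the real coefficients $h_P$. A set of strings has \emph{degree $d$} if each string acts on at most $d$ qubits and each qubit is acted on by at most $d$ strings. We call $H$ a \emph{$(d,M)$-Hamiltonian} if its nonzero terms form a set of degree $d$ and all $|h_P|\le M$. Both $d\ge2$ and $M\ge1$ are arbitrary constants, so expander graphs, critical points and coexisting phases are allowed. We write $|H|_1$, $|H|_2$, $|H|_\infty$ for the norms of the coefficient vector. Diagonal Hamiltonians are the classical Markov random fields. For an Ising model, $|H|_2$ is the Frobenius norm of the interaction matrix, up to a factor $\sqrt2$.

Recovering $H$ from $\rho_H$ is a central problem of quantum learning theory~\cite{AAKS21,HKT22,BLMT24,CAN25,Ber26,Yan26}. This literature assumes a supply of independent copies. At low temperature each copy may take a very long time to equilibrate, and a physical specimen is often one large system with few unknown parameters. We therefore study the following problem.

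\medskip\noindent\framebox{\begin{minipage}{0.97\textwidth}
\textbf{Single-Copy Hamiltonian Estimation:} A family $\cH$ of $(d,M)$-Hamiltonians is known. Measure one copy of $\rho_H$, for an unknown $H\in\cH$, and output $\hat H$ with $|\hat H-H|_2$ as small as possible.
\end{minipage}}\medskip

The problem contains its $\ell$-copy version, because $\rho_H^{\otimes\ell}$ is the Gibbs state of $\ell$ non-interacting replicas of $H$.

For Ising models the question goes back to Chatterjee~\cite{Cha07}, and Dagan, Daskalakis, Dikkala and Kandiros~\cite{DDDK21} answered it for general families in terms of metric entropy. Their method uses two features of classical data. One can condition on a subset of the spins and obtain a simpler model, and one can evaluate any number of statistics on the same sample. Both fail for quantum states. A non-commuting Gibbs state has no exact Markov property, and the observables that test different hypotheses disturb one another.

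We show that the classical guarantee nevertheless survives. Theorem~\ref{thm:main} bounds the error for every family by its metric entropy, using only single-qubit measurements. Theorem~\ref{thm:efficient} attains the same rate in polynomial time for convex families. Table~\ref{tbl} lists the resulting bounds. To our knowledge, no single-copy guarantee was known for general non-commuting Hamiltonians at low temperature, even with a bounded number of parameters.

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|}
\hline
\textbf{Family $\cH$} & \textbf{Single copy} & \textbf{$\ell$ copies}\\
\hline
Arbitrary & $\log N(\cH,1)$ & $\log N(\cH,1/\ell)/\ell$\\
Finite & $\log|\cH|$ & $\log|\cH|/\ell$\\
Combinations of $s$ out of $k$ known Hamiltonians & $s\log(nk)$ & $s\log(nk\ell)/\ell$\\
Convex of dimension $k$, in polynomial time & $k\log n$ & $k\log(n\ell)/\ell$\\
\hline
Lower bound, every linear family of dimension $k$ & $k$ & $k/\ell$\\
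\hline
\end{tabular}
\caption{The squared error $|\hat H-H|_2^2$, up to factors depending on $d$ and $M$. The trivial bound is $O(n)$. The covering number $N$ is given in Definition~\ref{def:cover}.}\label{tbl}
\end{table}

\section{Our Results}

\subsection{A general upper bound}

\begin{definition}\label{def:cover}
The covering number $N(\cH,\epsilon)$ is the least size of a set $\mathcal N\subseteq\cH$ such that every $H\in\cH$ has some $K\in\mathcal N$ with $|H-K|_1\le\epsilon$.
\end{definition}

A \emph{snapshot} $y$ of a state is obtained by measuring every qubit $i$ in an independent, uniformly random Pauli basis $\sigma_i$ and recording the bases and the outcomes $x_i\in\{\pm1\}$. For a string $P=\bigotimes_iP_i$ with support $S$, put
\[
P(y)=\prod_{i\in S}3x_i\mathbf 1[\sigma_i=P_i],
\]
and define $K(y)$ for Hamiltonians $K$ by linearity. This is the classical shadow estimate~\cite{HKP20}. The \emph{snapshot estimator} is any $\hat H\in\cH$ that minimizes over $\cH$, up to additive error $1$, the convex function
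\[
\varphi(K)=K(y)+F(K).
\]

\begin{theorem}\label{thm:main}
Let $\cH$ be any family of $(d,M)$-Hamiltonians, let $H\in\cH$, and let $y$ be a snapshot of one copy of $\rho_H$. With probability at least $1-\delta$,
\[
|\hat H-H|_2^2\le C(d,M)\bigl(\log N(\cH,1)+\log(2/\delta)\bigr),
\]
where $C(d,M)\le\exp(C_dM^2)$.
\end{theorem}

The members of $\cH$ may have different interaction graphs. The measurement does not depend on $\cH$.

Evaluating $\varphi$ requires the partition function, which is hard to approximate even classically~\cite{SS14}. Our second theorem avoids it by keeping the copy in a quantum computer.

\begin{theorem}\label{thm:efficient}
Let $\cH$ be a closed convex family of $(d,M)$-Hamiltonians on $n\ge2$ qubits. Suppose that its affine hull is given and has dimension $k\ge1$, and that Euclidean projection onto $\cH$ takes polynomial time. There is a polynomial-time quantum algorithm that receives one copy of $\rho_H$, where $H\in\cH$, and outputs $\hat H\in\cH$ with
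\[
\E|\hat H-H|_2^2\le C'(d,M)\,k\log n .
\]
More generally, given $\Delta\ge0$ and one copy of any state $\tau$ with relative entropy $D(\tau\|\rho_H)\le\Delta$, it achieves $\E|\hat H-H|_2^2\le C'(d,M)(k\log n+\Delta)$.
\end{theorem}

\begin{remark}[Limits of the bounds]
We assume bounded degree, whereas~\cite{DDDK21} also covers dense Ising models with bounded row sums. The dense quantum case remains open. Theorem~\ref{thm:efficient} holds in expectation, and our $C'(d,M)$ is a tower of exponentials of constant height. Some exponential dependence on $M$ is necessary: for $n\approx e^{2M}/100$, the Gibbs states of $M\sum_iZ_i$ and $(M-1)\sum_iZ_i$ are within trace distance $1/10$.
\end{remark}

\subsection{Applications of the upper bound}

In this subsection $O(\cdot)$ hides factors depending on $d$ and $M$. The proofs are in Section~\ref{sec:apps}.

\subsubsection{Estimation from a single copy}

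\begin{corollary}\label{cor:families}
Let $\cH$ be a family of $(d,M)$-Hamiltonians. With probability at least $1-\delta$, the snapshot estimator has squared error $O(m+\log(2/\delta))$, where
\begin{enumerate}
\item $m=\log|\cH|$ if $\cH$ is finite;
\item $m=k\log n$ if $\cH$ lies in an affine space of dimension $k$;
\item $m=s\log(nk)$ if each member is a linear combination of at most $s$ out of $k$ known Hamiltonians;
\item $m=k\log L$ if $\cH$ is the image of an $L$-Lipschitz map from $([-1,1]^k,\|\cdot\|_\infty)$ to $|\cdot|_1$, with $L\ge2$.
\end{enumerate}
\end{corollary}

For example, a translation-invariant Hamiltonian of fixed range has $O(1)$ free coefficients, each shared by $\Omega(n)$ terms. One copy determines all of them to within $O(\sqrt{\log n/n})$ at every temperature, and Theorem~\ref{thm:efficient} does so in polynomial time.

Garrison and Grover~\cite{GG18} asked whether a single eigenstate encodes the Hamiltonian, and argued that it does for systems obeying eigenstate thermalization. Within a family of small entropy, and for typical eigenstates, no such hypothesis is needed.

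\begin{corollary}\label{cor:eigen}
Let $H\in\cH$ and fix any orthonormal eigenbasis of $H$. Outside a set of eigenvectors of total Gibbs weight at most $\delta$, every eigenvector $\psi$ has the following property. From a snapshot of one copy of $\psi$, with probability at least $1-\delta$, the snapshot estimator has squared error $O(\log N(\cH,1)+\log(2/\delta))$.
\end{corollary}

The proof of Theorem~\ref{thm:main} also shows that different Hamiltonians have nearly orthogonal Gibbs states.

\begin{corollary}\label{cor:fidelity}
For all $(d,M)$-Hamiltonians $H$ and $K$,
\[
\tr\bigl|\sqrt{\rho_H}\sqrt{\rho_K}\bigr|\le\exp\bigl(-e^{-C_dM^2}|H-K|_2^2\bigr).
\]
\end{corollary}

\subsubsection{Estimation from several copies}

\begin{corollary}\label{cor:multi}
Snapshots of $\ell$ independent copies give squared error $O\bigl((\log N(\cH,1/\ell)+\log(2/\delta))/\ell\bigr)$ with probability at least $1-\delta$. For $\cH$ as in Theorem~\ref{thm:efficient}, a quantum algorithm achieves expected squared error $O(k\log(n\ell)/\ell)$ from $\ell$ copies in time polynomial in $n\ell$.
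\end{corollary}

\subsection{Lower bounds}

For linear families our rates are optimal up to the logarithm, whatever the family is.

\begin{theorem}\label{thm:lower}
Let $\cV$ be any $k$-dimensional linear space of Hamiltonians supported on a set of degree $d$, and let $\cH=\{H\in\cV:|H|_\infty\le1\}$. Every measurement of $\ell\ge1$ copies has $\sup_{H\in\cH}\E|\hat H-H|_2^2\ge c_dk/\ell$.
\end{theorem}

\section{Overview of Techniques}

\paragraph{From free energy to tail bounds.}
To take a union bound over a cover, we need each distant $K$ to satisfy $\varphi(K)>\varphi(H)$ except with probability $\exp(-c|K-H|_2^2)$. At low temperature observables need not concentrate around their means, so we bound an exponential moment directly. For $V=K-H$ and a small constant $\lambda$, we compare three quantities:
\[
e^{F(H)}\,\E e^{-\lambda V(y)},\qquad \tr e^{-H}e^{-\lambda V},\qquad \tr e^{-H-\lambda V}.
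\]
An operator inequality for the snapshot bounds the first by the second. The Golden--Thompson inequality compares the second and third in the wrong direction, so we prove a reverse form. Each step costs $O(\lambda^2|V|_2^2)$ in the exponent. Strong convexity of $F$ then gains $\Omega(\lambda|V|_2^2)$, which wins when $\lambda$ is small.

\paragraph{A score that works near equilibrium.}
The efficient algorithm needs a substitute for the gradient of the pseudo-likelihood. For each guess $K$ we construct efficiently measurable observables $G_K(W)$, linear in a direction $W$, such that \emph{every} state $\tau$ satisfies
\[
\tr\tau\,G_K(K-H)\ge c|K-H|_2^2-C\,D(\tau\|\rho_H).
\]
So the score reveals a direction of progress from any starting point, in any state whose free energy is nearly minimal. The score has two parts. One measures the violation of detailed balance, and is effective when $K$ nearly commutes with $H$. The other measures the violation of stationarity, and is effective otherwise. To handle all $\tau$ at once we use the Gibbs variational principle, by which the worst $\tau$ is itself the Gibbs state of a perturbed Hamiltonian. This plays the role of the conditioning argument of~\cite{DDDK21}.

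\paragraph{Measuring one copy many times.}
We run projected gradient steps and measure the score on the same copy in every round. The copy need not stay close to $\rho_H$ in trace distance. However, weakly measuring the $k$ components of the score adds only $O(k)$ energy, and remembering $O(k)$ bits of the result removes only $O(k)$ entropy on average. After $O(\log n)$ rounds the excess free energy is $O(k\log n)$. By the inequality above, the copy remains useful until the squared error reaches that level.

\section{Comparison to Prior Work}

\paragraph{Comparison with multiple-copy bounds.}
Anshu, Arunachalam, Kuwahara and Soleimanifar~\cite{AAKS21} proved the first polynomial sample bound. The snapshot estimator is their maximum-entropy estimator, restricted to $\cH$ and fed a single shadow. Their analysis is also based on strong convexity of $F$, with a constant of order $1/n$. We need a constant independent of $n$ and include a short proof. Haah, Kothari and Tang~\cite{HKT22} gave optimal bounds at high temperature, and Bakshi, Liu, Moitra and Tang~\cite{BLMT24} gave a polynomial-time algorithm at all temperatures. On lattices, Chen, Anshu and Nguyen~\cite{CAN25} reached nearly optimal dependence on $n$ and the accuracy. Subsequent work treats structure learning~\cite{Ber26}, the optimal exponential order in the inverse temperature, by projected stochastic gradient descent~\cite{Yan26}, and metastable states~\cite{WYC26,Yan26}. These algorithms estimate each coefficient by averaging over copies. For unrestricted families their entrywise guarantees are stronger than our Euclidean ones, but they do not apply to one copy. Quantum forms of score matching are proposed in~\cite{DL26,SJL26}.

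\paragraph{Comparison with single-sample bounds.}
The classical theory is developed in~\cite{Cha07,BM18,GM20,DDDK21}, and Theorem~\ref{thm:main} is modeled on the main theorem of the last paper. On the quantum side, Rouz\'e and Stilck Fran\c ca~\cite{RF24} recover extensive observables from few copies, under a transportation inequality that holds in weakly correlated regimes. Garc\'ia-Pintos et al.~\cite{GP24} bound the quantum Fisher information of thermal states. The linear equations of~\cite{QR19,BAL19} recover a Hamiltonian from accurate expectation values in one stationary state, which requires many copies and a non-degeneracy condition.

\paragraph{Borrowed tools.}
Gaussian filtering of the Kubo--Martin--Schwinger (KMS) condition comes from~\cite{CKG23,CAN25}, and identity~\eqref{eq:duhamel} is a relative of the identifiability equation of~\cite{CAN25}. Controlling $[H,K]$ by stationarity and a double commutator is an idea of~\cite{BLMT24}. We also use Lieb--Robinson bounds~\cite{LR72}, energy tail bounds in the style of~\cite{AKL16}, passivity~\cite{PW78}, and the Bogoliubov and Falk--Bruch inequalities (see~\cite{DLS78}). Other complements to Golden--Thompson appear in~\cite{HP93}. Charging adaptivity to the information extracted follows Russo and Zou~\cite{RZ16}. Reusing quantum data through weak measurements is familiar from~\cite{AR19}, where damage is measured in trace distance and the state is a product.

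\section{Further Notation and Definitions}\label{sec:prelim}

The letters $C$ and $c$ denote positive constants that depend only on $d$, except in Section~\ref{sec:efficient}, where they may also depend on $M$. The three lemmas of this section are versions of standard facts and are proved in Appendix~\ref{sec:technical}.

\paragraph{Standard notation.}
We write $\|\cdot\|$ for the operator norm, $\ad_KX=[K,X]$, and $\alpha^K_t(X)=e^{itK}Xe^{-itK}$. For a state $\tau$, we write $\tau(X)=\tr\tau X$, and $S(\tau)$ is the von Neumann entropy. Shannon entropy is $\Ent$. Definition~\eqref{eq:gibbs} makes sense for every Hermitian $H$, and we put $\omega_H(X)=\tr\rho_HX$. The relative entropy is the excess free energy:
\begin{equation}\label{eq:free}
D(\tau\|\rho_H)=\tau(H)-S(\tau)+F(H)\ge0 .
\end{equation}
Also $|F(H)-F(K)|\le\|H-K\|$. If $\phi_w$ is the density of $\mathcal N(0,w^2)$ and $\beta\in\R$, then
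\begin{equation}\label{eq:gauss}
\exp\Bigl(\beta\ad_K-\tfrac{w^2}2\ad_K^2\Bigr)=\int_\R\phi_w(s+i\beta)\,\alpha^K_s\,ds,\qquad |\phi_w(s+i\beta)|=e^{\beta^2/2w^2}\phi_w(s).
\end{equation}

The letter $\sigma$ ranges over the $3n$ single-qubit Pauli operators. For $V=\sum_Pv_PP$ supported on a set of degree $d$, let $O_\sigma=[V,\sigma]$ and $v_\sigma=\|O_\sigma\|$. Then
\begin{equation}\label{eq:vsigma}
|V|_2^2\le\sum_\sigma v_\sigma^2\le C|V|_2^2 .
\end{equation}
Indeed, $O_\sigma=2\sum v_PP\sigma$, summed over the at most $d$ terms that anticommute with $\sigma$. Every term anticommutes with some $\sigma$, and the operator norm dominates the Euclidean norm of the Pauli coefficients.

\paragraph{Duhamel forms.}
For Hermitian $H$ and $a\in[0,1]$, define the inner product
\[
\langle X,Y\rangle^H_a=\tr\bigl[\rho_H^{1-a}X^\dagger\rho_H^aY\bigr].
\]
By H\"older's inequality its absolute value is at most $\|X\|\|Y\|$. Suppose that $Y(a)$ solves $Y'(a)=[K,Y(a)]$. The derivative of $\langle X,Y(a)\rangle^H_a$ in $a$ is $\langle X,[K-H,Y(a)]\rangle_a^H$, so
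\begin{equation}\label{eq:duhamel}
\omega_H\bigl(Y(1)X^\dagger-X^\dagger Y(0)\bigr)=\int_0^1\langle X,[K-H,Y(a)]\rangle^H_a\,da .
\end{equation}
Let $e_j$ and $p_j$ be the eigenvalues of $H$ and $\rho_H$. To an operator $O$, written in the eigenbasis, we attach the measure $\mu_O=\sum_{j,l}p_j|O_{lj}|^2\delta_{e_l-e_j}$. Its mass is $\omega_H(O^\dagger O)$, and $\langle O,O\rangle_a^H=\int e^{-a\nu}d\mu_O(\nu)$.

\begin{lemma}\label{lem:faithful}
Let $H$ be any Hermitian operator and $S$ a set of qubits such that $\|[H,Z]\|\le b\|Z\|$ for all $Z$ supported on $S$. Put $\theta=2^{-|S|}e^{-2b}$. For every $O$ supported on $S$ and every $a\in[0,1]$,
\[
\omega_H(O^\dagger O)\ge\theta\|O\|^2,\qquad \langle O,O\rangle_a^H\ge\theta e^{-b/\sqrt\theta}\|O\|^2 .
\]
\end{lemma}

\paragraph{Locality.}
Nested commutators obey the following bounds.

\begin{lemma}\label{lem:nested}
Let $H,V$ be $(d,M)$-Hamiltonians and $P$ a string on at most $3d$ qubits. For all $m\ge0$,
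\[
\|\ad_V^mP\|\le(CM)^mm!,\qquad \|\ad_V^{m+2}H\|\le(CM)^{m+1}m!\,|V|_2^2 .
\]
\end{lemma}

Fix a set $\cP$ of degree $d$, and call two qubits adjacent if a string of $\cP$ acts on both. The ball $B(i,r)$ has at most $g^r$ qubits, where $g=d^2$. For an integer $p\ge0$ define
\[
\|Y\|_{i,p}=\inf\sum_{r\ge0}g^{pr}\|Y_r\|,\qquad
\|X\|_{[p]}=\inf\Bigl(\sum_i\|X_i\|_{i,p}^2\Bigr)^{1/2}.
\]
The first infimum is over decompositions $Y=\sum_rY_r$ with $Y_r$ supported on $B(i,r)$, and the second is over $X=\sum_iX_i$. Both norms are invariant under adjoints, and the first is submultiplicative. We only use $p\le10$. If $W$ is supported on $\cP$, or on products of two overlapping strings of $\cP$, then $\|W\|_{[p]}\le C|W|_2$. If $V$ is supported on $\cP$ and $\sigma$ acts on $i$, then $\|O_\sigma\|_{i,p}\le Cv_\sigma$.

\begin{lemma}\label{lem:local}
Let $H$ be a $(d,M)$-Hamiltonian supported on $\cP$. For all operators $X,Y,Y_i$:
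\begin{enumerate}
\item[(a)] $\|[H,Y]\|_{i,p}\le CM\|Y\|_{i,p+1}$;
\item[(b)] $\|\alpha^H_tY\|_{i,p}\le Ce^{CM|t|}\|Y\|_{i,p+2}$;
\item[(c)] $\sum_i\|[Y_i,X]\|\le4\bigl(\sum_i\|Y_i\|_{i,2}^2\bigr)^{1/2}\|X\|_{[2]}$, and hence $\|[Y,X]\|\le4\|Y\|_{[2]}\|X\|_{[2]}$.
\end{enumerate}
Parts (a) and (b) imply the same bounds for the norms $\|\cdot\|_{[p]}$.
\end{lemma}

\section{Analyzing the Snapshot Estimator}\label{sec:main}

\subsection{Overview of the proof}

Theorem~\ref{thm:main} reduces to a statement about one alternative.

\begin{lemma}\label{lem:one}
There are $\lambda,c_*\in[e^{-CM^2},1]$ with the following property. Let $H,K$ be $(d,M)$-Hamiltonians, let $V=K-H$, and let $y$ be a snapshot of $\rho_H$. Then both $\omega_H(e^{-\lambda V})$ and $\E e^{-\lambda V(y)}$ are at most
\[
\exp\bigl(\lambda(F(K)-F(H))-c_*|V|_2^2\bigr).
\]
\end{lemma}

Its proof combines three lemmas. The snapshot has measurement operators $\Pi_y=\bigotimes_i(I+x_i\sigma_i)/6$. For a real function $f$ of the snapshot let $\cM(f)=\sum_yf(y)\Pi_y$. Then $\E f(y)=\omega_H(\cM(f))$, and $\cM(P(\cdot))=P$ for every string $P$.

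\begin{lemma}\label{lem:snapshot}
If $W$ is a $(d,1)$-Hamiltonian, then $\cM(e^{W(\cdot)})\preceq e^{C|W|_2^2}\,e^W$.
\end{lemma}

\begin{lemma}\label{lem:gt}
For all Hermitian matrices $A$ and $B$,
\[
\tr e^Ae^B\le\tr\exp\bigl(B+\cosh(\tfrac12\ad_B)A\bigr).
\]
\end{lemma}

\begin{lemma}\label{lem:convex}
There is $\kappa\in[e^{-CM^2},1]$ such that, for all $(d,M)$-Hamiltonians $H,K$ and all $\lambda\in[0,1]$,
\[
F((1-\lambda)H+\lambda K)\le(1-\lambda)F(H)+\lambda F(K)-\kappa\lambda(1-\lambda)|K-H|_2^2 .
\]
Consequently, every state $\tau$ satisfies $D(\tau\|\rho_H)+D(\tau\|\rho_K)\ge\frac\kappa2|K-H|_2^2$.
\end{lemma}

We prove these in order, and then deduce Lemma~\ref{lem:one} and the theorem.

\subsection{Exponential moments of a snapshot}

\begin{proof}[Proof of Lemma~\ref{lem:snapshot}]
Write $W=\sum_Pw_PP$. For $s\in[0,1]$ let $f_s(y)=e^{sW(y)}$ and $\Theta_s=\cM(f_s)$. Fix a term $P$ with support $S$, and split $y=(u,z)$ into its parts on $S$ and off $S$. Define Hermitian operators on $S$ by
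\[
A_u=P(u)\Pi_u-\tfrac12(P\Pi_u+\Pi_uP).
\]
They satisfy $\sum_uA_u=0$ and $\sum_u\|A_u\|\le C$.

Let $\bar w_P\le d^2$ be the sum of $|w_Q|$ over the terms $Q$ that meet $S$. Let $f^0(z)$ be $f_s$ with those terms deleted from the exponent. Then $|f_s-f^0|\le C\bar w_Pf^0$ and $f^0\le Cf_s$. Since $\sum_uA_u=0$,
\[
R_P:=\cM(P(\cdot)f_s)-\tfrac12(P\Theta_s+\Theta_sP)=\sum_{u,z}\bigl(f_s(u,z)-f^0(z)\bigr)A_u\otimes\Pi_z .
\]
As $\Pi_z\succeq0$, this gives $\pm R_P\preceq C\bar w_P\cM(f^0)\preceq C\bar w_P\Theta_s$. Each term meets at most $d^2$ terms, so $\sum_P|w_P|\bar w_P\le C|W|_2^2$. Therefore
\[
\frac{d\Theta_s}{ds}-\tfrac12(W\Theta_s+\Theta_sW)=\sum_Pw_PR_P\preceq C|W|_2^2\,\Theta_s .
\]
So $e^{-Cs|W|_2^2}e^{-sW/2}\Theta_se^{-sW/2}$ is non-increasing in the semidefinite order. It equals $I$ at $s=0$, and the lemma follows by taking $s=1$.
\end{proof}

\subsection{A reverse Golden--Thompson inequality}

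\begin{proof}[Proof of Lemma~\ref{lem:gt}]
Let $T=e^{B/2}e^Ae^{B/2}$ and $\tau=T/\tr T$. The Araki--Lieb--Thirring inequality~\cite{Ara90} states that $\tr(YXY)^r\le\tr Y^rX^rY^r$ for $X,Y\succeq0$ and $r\ge1$. Thus $\tr T^r\le\tr e^{rA}e^{rB}$, with equality at $r=1$. Comparing right derivatives at $r=1$ gives
\[
\tr T\log T\le\tr TB+\tr Ae^Ae^B .
\]
The last trace equals both $\tr Te^{B/2}Ae^{-B/2}$ and $\tr Te^{-B/2}Ae^{B/2}$. It therefore equals their average, $\tr T\cosh(\frac12\ad_B)A$. Dividing by $\tr T$,
\[
\log\tr T\le S(\tau)+\tau\bigl(B+\cosh(\tfrac12\ad_B)A\bigr).
\]
By~\eqref{eq:free}, $S(\tau)+\tau(X)\le\log\tr e^X$ for every Hermitian $X$.
\end{proof}

\subsection{Strong convexity of the log-partition function}

\begin{proof}[Proof of Lemma~\ref{lem:convex}]
After doubling $d$, we may assume that $H$ and $K$ are supported on one set $\cP$ of degree $d$. Let $V=K-H$. We bound the second derivative of $F$ in direction $V$ at an arbitrary point of the segment, which we rename $H$. Write $\omega=\omega_H$, $\bar V=V-\omega(V)$ and $(X,Y)=\int_0^1\langle X,Y\rangle^H_a\,da$. The second derivative is $b^2:=(\bar V,\bar V)$, and we must show $b\ge e^{-CM^2}|V|_2$.

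Taking $K=0$ in~\eqref{eq:duhamel} gives $(X,[H,Y])=\omega([X^\dagger,Y])$. Cauchy--Schwarz then yields Bogoliubov's inequality,
\begin{equation}\label{eq:bog}
|\omega([V,X])|^2\le b^2\,\bigl\|[[H,X]^\dagger,X]\bigr\|.
\end{equation}
In the eigenbasis, $(\cdot,\cdot)$ weighs the entry $(j,l)$ by the logarithmic mean of $p_j$ and $p_l$. The arithmetic mean is larger by the factor $\frac\nu2\coth\frac\nu2\le1+|\nu|$, where $\nu=e_l-e_j$. By Cauchy--Schwarz and Lemma~\ref{lem:nested},
\begin{equation}\label{eq:fb}
\omega(\bar V^2)\le b^2+b\,([H,V],[H,V])^{1/2}\le b^2+C\sqrt M\,b\,|V|_2 .
\end{equation}

Now define
\[
A_\sigma=\exp\bigl(-\ad_H^2/(2M^2)\bigr)O_\sigma^\dagger,\qquad A'_\sigma=e^{-H}A_\sigma e^H .
\]
Cyclicity of the trace gives the KMS identity $\omega(ZA'_\sigma)=\omega(A_\sigma Z)$ for all $Z$. By~\eqref{eq:gauss} and Lemma~\ref{lem:local}(b), both operators have $\|\cdot\|_{i,3}$-norm at most $e^{CM^2}v_\sigma$, where $i$ is the qubit of $\sigma$. Hence
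\[
X_1=\sum_\sigma(\sigma A'_\sigma-A_\sigma\sigma),\qquad X_2=\sum_\sigma A_\sigma\sigma
\]
have $\|\cdot\|_{[3]}$-norm at most $e^{CM^2}|V|_2$. Expanding $O_\sigma=\bar V\sigma-\sigma\bar V$ and using the KMS identity,
\[
\sum_\sigma\omega(A_\sigma O_\sigma)=\omega(\bar VX_1)+\omega([V,X_2]).
\]
The same identity gives $\omega(X_1^\dagger X_1)=\sum_\sigma\omega([A_\sigma,X_1^\dagger]\sigma)$, which is at most $e^{CM^2}|V|_2^2$ by Lemma~\ref{lem:local}(c). We bound $\omega(\bar VX_1)$ by Cauchy--Schwarz and~\eqref{eq:fb}, and $\omega([V,X_2])$ by~\eqref{eq:bog} and Lemma~\ref{lem:local}(a,c). The result is
\begin{equation}\label{eq:upperA}
\sum_\sigma\omega(A_\sigma O_\sigma)\le e^{CM^2}|V|_2\bigl(b+\sqrt{b|V|_2}\bigr).
\end{equation}

For a lower bound, note that $\omega(A_\sigma O_\sigma)=\int e^{-\nu^2/(2M^2)}d\mu_{O_\sigma}(\nu)$. By Lemma~\ref{lem:faithful} with $S=B(i,1)$, this measure has mass at least $e^{-CM}v_\sigma^2$. For $z=\pm c/M$, Lemma~\ref{lem:nested} gives
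\[
\int e^{2z\nu}d\mu_{O_\sigma}(\nu)\le\|e^{z\ad_H}O_\sigma\|^2\le Cv_\sigma^2 .
\]
So at least half of the mass lies in $|\nu|\le CM^2$, and $\omega(A_\sigma O_\sigma)\ge e^{-CM^2}v_\sigma^2$. Together with~\eqref{eq:vsigma} and~\eqref{eq:upperA}, this proves $b\ge e^{-CM^2}|V|_2$.

The last claim of the lemma follows from the case $\lambda=\frac12$, since by~\eqref{eq:free}
\[
D(\tau\|\rho_H)+D(\tau\|\rho_K)=2D(\tau\|\rho_{(H+K)/2})+F(H)+F(K)-2F\bigl(\tfrac{H+K}2\bigr).\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:one} and Theorem~\ref{thm:main}}

\begin{proof}[Proof of Lemma~\ref{lem:one}]
The difference $V$ is a $(2d,2M)$-Hamiltonian. For $\lambda\le c/M$, summing the power series with Lemma~\ref{lem:nested} gives
\[
\bigl\|\cosh(\tfrac\lambda2\ad_V)H-H\bigr\|\le CM\lambda^2|V|_2^2 .
\]
Apply Lemma~\ref{lem:gt} with $A=-H$ and $B=-\lambda V$, and then Lemma~\ref{lem:convex}:
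\begin{align*}
\log\omega_H(e^{-\lambda V})&\le F(H+\lambda V)-F(H)+CM\lambda^2|V|_2^2\\
&\le\lambda(F(K)-F(H))-\bigl(\kappa\lambda/2-CM\lambda^2\bigr)|V|_2^2 .
\end{align*}
By Lemma~\ref{lem:snapshot}, applied to $-\lambda V$, the same bound holds for $\log\E e^{-\lambda V(y)}$ with a larger $C$. Take $\lambda=c\kappa/M$ with $c$ small, and $c_*=\kappa\lambda/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal N$ be a cover of size $N(\cH,1)$ and put $u=3^d+2$. Since $\varphi(K)-\varphi(H)=V(y)+F(K)-F(H)$, Lemma~\ref{lem:one} and Markov's inequality give
\[
\Pr[\varphi(K)\le\varphi(H)+u]\le\exp\bigl(u-c_*|K-H|_2^2\bigr).
\]
Thus, with probability at least $1-\delta$, every $K\in\mathcal N$ with $\varphi(K)\le\varphi(H)+u$ has $c_*|K-H|_2^2\le u+\log(|\mathcal N|/\delta)$. Choose $K\in\mathcal N$ with $|K-\hat H|_1\le1$. On $\cH$ the function $\varphi$ is $(3^d+1)$-Lipschitz for $|\cdot|_1$, so $\varphi(K)\le\varphi(\hat H)+3^d+1\le\varphi(H)+u$. Finally, $|\hat H-H|_2\le|K-H|_2+1$.
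\end{proof}

\section{Applications}\label{sec:apps}

\begin{proof}[Proof of Corollary~\ref{cor:families}]
Part 1 is immediate. Every $(d,M)$-Hamiltonian has $|H|_1\le dMn$. By comparing volumes, a $1$-separated set of them in a $k$-dimensional affine space has at most $(1+4dMn)^k$ elements. A maximal separated set is a cover, which proves part 2. For part 3, take a union over the $\binom ks$ subspaces. For part 4, take the image of a grid with $\lceil L\rceil^k$ points.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eigen}]
Apply Theorem~\ref{thm:main} with $\delta^2$ in place of $\delta$. The failure probability on $\rho_H$ is the Gibbs-weighted average of the failure probabilities on the eigenvectors. Now use Markov's inequality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fidelity}]
Insert $e^{-\lambda V/2}e^{\lambda V/2}$ between the square roots. By H\"older's inequality the trace norm is at most $\bigl(\omega_H(e^{-\lambda V})\,\omega_K(e^{\lambda V})\bigr)^{1/2}$. Apply Lemma~\ref{lem:one} to $(H,K)$ and to $(K,H)$. The terms involving $F$ cancel.
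\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:multi}]
Replace each Hamiltonian by the sum of $\ell$ replicas on disjoint qubits. This linear map preserves $d$ and $M$, and multiplies both $|\cdot|_1$ and $|\cdot|_2^2$ by $\ell$. Apply Theorems~\ref{thm:main} and~\ref{thm:efficient} to the image of $\cH$.
\end{proof}

\section{A Polynomial-Time Algorithm}\label{sec:efficient}

This section proves Theorem~\ref{thm:efficient}. Constants may now depend on $M$. A generic point of the convex set $\cH$ uses every string that occurs in $\cH$, so all members are supported on one set $\cP$ of degree $d$. Throughout, $H,K\in\cH$, $V=K-H$ and $\alpha_t=\alpha_t^K$.

\subsection{The score}

Fix constants $\eta\in(0,\frac12]$, $T>0$ and $\Lambda>0$, which will be chosen in this order. For $a\in[0,1]$ define the map
\[
q_a=\exp\Bigl(\tfrac12\bigl(a-\tfrac12\bigr)\ad_K-\tfrac{\eta^2}2\ad_K^2\Bigr),
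\]
and put $Y_\sigma(a)=q_a^2\sigma$. Then $Y_\sigma'(a)=[K,Y_\sigma(a)]$. For a Hamiltonian $W$ supported on $\cP$, let
\begin{align*}
J_K(W)&=\frac1T\int_0^T\alpha_t\Bigl(\sum_\sigma Y_\sigma(1)[W,\sigma]^\dagger-[W,\sigma]^\dagger Y_\sigma(0)\Bigr)dt,\\
G_K(W)&=J_K(W)+\Lambda\,[K,[K,W]].
\end{align*}
Both are linear in $W$. They are Hermitian, because $Y_\sigma(1)^\dagger=Y_\sigma(0)$ and $[W,\sigma]$ is anti-Hermitian. By~\eqref{eq:gauss} and Lemma~\ref{lem:local},
\begin{equation}\label{eq:Gnorm}
\|J_K(W)\|_{[4]}\le C_{\eta,T}|W|_2,\qquad\|G_K(W)\|_{[4]}\le C_{\eta,T,\Lambda}|W|_2 .
\end{equation}

\begin{lemma}\label{lem:score}
The constants $\eta,T,\Lambda$ can be chosen, depending only on $d$ and $M$, so that every state $\tau$ and every $W$ supported on $\cP$ satisfy
\begin{align}
\tau(G_K(W))&\le C|W|_2\bigl(|V|_2+\sqrt{D(\tau\|\rho_H)}\bigr),\label{eq:lip}\\
\tau(G_K(V))&\ge c|V|_2^2-C\,D(\tau\|\rho_H).\label{eq:mono}
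\end{align}
\end{lemma}

Fix $\tau$ and write $D=D(\tau\|\rho_H)$. We use two facts. First, for Hermitian $X$ and $\lambda>0$, the quantity $\tau(X)+D(\tau\|\rho_H)/\lambda$ is minimized by the Gibbs state of $H+\lambda X$, by~\eqref{eq:free}. Hence
\begin{equation}\label{eq:var}
\tau(X)\ge\omega_{H+\lambda X}(X)-D/\lambda .
\end{equation}
Second, for \emph{any} Hermitian $H'$, local or not, identity~\eqref{eq:duhamel} gives
\begin{equation}\label{eq:response}
\omega_{H'}(J_K(W))=\sum_\sigma\frac1T\int_0^T\!\!\int_0^1\bigl\langle\alpha_t[W,\sigma],\,[K-H',\alpha_tY_\sigma(a)]\bigr\rangle^{H'}_a\,da\,dt .
\end{equation}

\begin{proof}[Proof of~\eqref{eq:lip}]
This holds for any fixed $\eta,T,\Lambda$. Since $\rho_{H'}$ commutes with $H'$, we have $\omega_{H'}([K,[K,W]])=\omega_{H'}([K-H',[K,W]])$. Together with~\eqref{eq:response} and Lemma~\ref{lem:local}, this gives
\[
|\omega_{H'}(G_K(W))|\le C|W|_2\,\|K-H'\|_{[2]} .
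\]
Apply~\eqref{eq:var} with $X=-G_K(W)$. By~\eqref{eq:Gnorm}, we get $\tau(G_K(W))\le C|W|_2(|V|_2+\lambda|W|_2)+D/\lambda$. Optimize over $\lambda>0$.
\end{proof}

\subsection{Monotonicity of the score}

Let $U=i[V,H]=i[V,K]$. It has bounded degree and bounded coefficients, and $|U|_2\le C|V|_2$. The next two lemmas handle small and large $U$, respectively.

\begin{lemma}\label{lem:balance}
For suitable $\eta$ and $T$ there are $c_1,C_1>0$ such that
\[
\tau(J_K(V))\ge c_1|V|_2^2-C_1|V|_2|U|_2-C_1D .
\]
\end{lemma}

\begin{proof}
Here $C$ is independent of $\eta$ and $T$, while $C'$ may depend on both. Let $J=J_K(V)$, $\lambda\in(0,1]$ and $H'=H+\lambda J$. In view of~\eqref{eq:var}, we bound $\omega_{H'}(J)$ from below. Put $\epsilon=|U|_2+\lambda|V|_2$ and
\[
R_t=\alpha_{-t}(K-H')-V=\int_0^t\alpha_{-s}(U)\,ds-\lambda\alpha_{-t}(J).
\]
Then $\|R_t\|_{[2]}\le C'e^{C|t|}\epsilon$. For $\sigma$ on qubit $i$, let $r_\sigma(t)$ be the maximum of $\|[R_t,Z]\|$ over $Z$ of norm at most $1$ supported on $B(i,1)$. By Lemma~\ref{lem:local}(c),
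\begin{equation}\label{eq:rt}
\sum_\sigma v_\sigma r_\sigma(t)\le C'e^{C|t|}|V|_2\,\epsilon .
\end{equation}
Define the time-averaged inner product
\[
\{X,Y\}_a=\frac1T\int_0^T\langle\alpha_tX,\alpha_tY\rangle_a^{H'}dt .
\]

\emph{Step 1: moving the commutator inside the filter.} For every real $t$,
\[
[K-H',\alpha_t\sigma]=\alpha_t\bigl(O_\sigma+[R_t,\sigma]\bigr).
\]
Expand $q_a^2$ by~\eqref{eq:gauss} and substitute into~\eqref{eq:response}. The terms containing $R$ are bounded by~\eqref{eq:rt}, integrated against a Gaussian. So
\[
\omega_{H'}(J)\ge\sum_\sigma\int_0^1\mathrm{Re}\{O_\sigma,q_a^2O_\sigma\}_a\,da-C'|V|_2\epsilon .
\]

\emph{Step 2: completing the square.} Shifting the interval of integration shows that
\[
\bigl|\{X,\alpha_sY\}_a-\{\alpha_{-s}X,Y\}_a\bigr|\le\frac{2|s|}T\|X\|\|Y\|.
\]
The kernel of $q_a$ in~\eqref{eq:gauss} turns into its complex conjugate under $s\mapsto-s$. We may therefore move one factor $q_a$ to the first argument:
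\[
\mathrm{Re}\{O_\sigma,q_a^2O_\sigma\}_a\ge\{q_aO_\sigma,q_aO_\sigma\}_a-C_\eta v_\sigma^2/T,
\]
where $C_\eta$ does not depend on $T$. The first term on the right is non-negative for every $a$.

\emph{Step 3: bounding the square from below.} The form $\langle\alpha_t\,\cdot\,,\alpha_t\,\cdot\,\rangle_a^{H'}$ is the Duhamel form of $\alpha_{-t}H'=H-R_t$. If $r_\sigma(t)\le1$, then Lemma~\ref{lem:faithful} applies to this operator with $S=B(i,1)$ and $b=2d^3M+1$. It gives
\[
\langle\alpha_tO_\sigma,\alpha_tO_\sigma\rangle_a^{H'}\ge c_0v_\sigma^2,
\]
where $c_0$ depends only on $d$ and $M$. The kernel of $q_a$ integrates to $1$, so for $|a-\frac12|\le\eta$ we have $\|q_aO_\sigma-O_\sigma\|\le2\eta\|[K,O_\sigma]\|\le C\eta v_\sigma$. Choose $\eta$ so that $C\eta\le\sqrt{c_0}/2$. For these $a$, the triangle inequality gives
\[
\langle\alpha_tq_aO_\sigma,\alpha_tq_aO_\sigma\rangle_a^{H'}\ge\frac{c_0}4v_\sigma^2\bigl(1-r_\sigma(t)\bigr).
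\]
This inequality also holds, trivially, when $r_\sigma(t)>1$.

We combine the three steps, using $v_\sigma\le C$ and~\eqref{eq:rt} once more:
\[
\omega_{H'}(J)\ge\Bigl(\frac{c_0\eta}2-\frac{C_\eta}T\Bigr)\sum_\sigma v_\sigma^2-C'|V|_2\bigl(|U|_2+\lambda|V|_2\bigr).
\]
Choose $T$ large and then $\lambda$ small, and apply~\eqref{eq:vsigma} and~\eqref{eq:var}.
\end{proof}

\begin{lemma}\label{lem:stationary}
There are $c_2,C_2>0$ such that, for every $p\in(0,1]$,
\[
\tau([K,[K,V]])\ge c_2|U|_2^2-C_2p|V|_2^2-3D/p^2 .
\]
\end{lemma}

\begin{proof}
Let $U'=i[V,U]$, so that $[K,[K,V]]=U'+i[H,U]$. The two Hamiltonians
\[
H_\pm=H\pm pU+\tfrac{p^2}2U'
\]
have degree and coefficients bounded independently of $p$. By Taylor's theorem and Lemma~\ref{lem:nested}, they lie within $Cp^3|V|_2^2$ of $e^{\pm ipV}He^{\mp ipV}$ in operator norm. Hence $|F(H_\pm)-F(H)|\le Cp^3|V|_2^2$. By Lemma~\ref{lem:convex} and~\eqref{eq:free},
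\[
c_2p^2|U|_2^2\le D(\tau\|\rho_{H_+})+D(\tau\|\rho_{H_-})\le2D+p^2\tau(U')+Cp^3|V|_2^2 .
\]
For the other term, let $\tilde H=e^{-ipU}He^{ipU}$. Then $F(\tilde H)=F(H)$, and in the same way
\[
0\le D(\tau\|\rho_{\tilde H})\le D+p\,\tau(i[H,U])+Cp^2|U|_2^2 .
\]
Divide the first inequality by $p^2$ and the second by $p$, add them, and use $|U|_2\le C|V|_2$.
\end{proof}

\begin{proof}[Proof of~\eqref{eq:mono}]
Take $\Lambda=C_1^2/(2c_1c_2)$, so that $C_1|V|_2|U|_2\le\frac{c_1}2|V|_2^2+\Lambda c_2|U|_2^2$. Choose $p$ with $\Lambda C_2p\le c_1/4$. Adding Lemma~\ref{lem:balance} to $\Lambda$ times Lemma~\ref{lem:stationary} gives~\eqref{eq:mono} with $c=c_1/4$.
\end{proof}

\subsection{Measuring the score}

Let $\cV$ be the $k$-dimensional space of directions of $\cH$, with orthonormal basis $W_1,\dots,W_k$. Note that $k\le dn$. A dot denotes the Euclidean product of coefficient vectors. Put $G_j=G_K(W_j)$. By~\eqref{eq:Gnorm} and Lemma~\ref{lem:local}(a,c),
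\begin{equation}\label{eq:Gj}
\|G_j\|\le C\sqrt n,\qquad\|[G_j,[G_j,H]]\|\le C .
\end{equation}

A \emph{round} at $K$ starts from $Z_0=0$ and makes $L=kn^2$ steps. Step $l$ draws $j\in\{1,\dots,k\}$ uniformly and applies to the system the measurement with Kraus operators
\[
\cos\Bigl(\frac{G_j}{2n}-\frac{x\pi}4\Bigr),\qquad x\in\{\pm1\}.
\]
It then sets $Z_l=Z_{l-1}+xW_j/n$. In a state $\tau'$ the mean of $x$ is $\tau'(\sin(G_j/n))$. If $x$ is ignored, the measurement acts as conjugation by $e^{\pm iG_j/(2n)}$ with a uniformly random sign.

\begin{lemma}\label{lem:round}
Run a round on a state $\tau$. Let $D=D(\tau\|\rho_H)$ and $\Gamma=D+k\log n$.
\begin{enumerate}
\item[(a)] Let $z$ be a function of the indices and outcomes of the first $l\le L$ steps, and let $\tau_z$ be the state after these steps, conditioned on $z$. Then $\E D(\tau_z\|\rho_H)\le D+Ck+\Ent(z)$.
\item[(b)] There are constants $0<c_3\le1\le C_3$ such that
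\[
\E[V\cdot Z_L]\ge c_3|V|_2^2-C_3\Gamma,\qquad\E|Z_L|_2^2\le C_3(|V|_2^2+\Gamma).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\bar\tau_l$ be the unconditioned state after $l$ steps. Each step applies a mixture of unitaries to it, so its entropy does not decrease. The first-order change of the energy cancels between the two signs. By~\eqref{eq:Gj}, each step therefore adds at most $C/n^2$ to the mean of $H$. Thus $D(\bar\tau_l\|\rho_H)\le D+Ck$. Finally, $\bar\tau_l=\E\tau_z$, and the entropy of a mixture satisfies $S(\bar\tau_l)\le\E S(\tau_z)+\Ent(z)$.

(b) Consider one step applied to a state $\tau'$, and fix $W\in\cV$. From $|\sin u-u|\le|u|^3$, \eqref{eq:Gj} and $k\le dn$, we get
\begin{equation}\label{eq:drift}
\Bigl|\E\bigl[W\cdot(Z_{l+1}-Z_l)\bigr]-\frac{\tau'(G_K(W))}L\Bigr|\le\frac{C|W|_2}L .
\end{equation}
Take $W=V$ and $\tau'=\bar\tau_l$, apply~\eqref{eq:mono}, and sum over $l$. This gives $\E[V\cdot Z_L]\ge c|V|_2^2-C(D+k)-C|V|_2$, which implies the first claim.

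For the second claim, condition on $Z_l$. It takes at most $(2L+1)^k$ values, so part (a) gives $\E D(\tau_{Z_l}\|\rho_H)\le C\Gamma$. Use~\eqref{eq:drift} with $W=Z_l$ and $\tau'=\tau_{Z_l}$, followed by~\eqref{eq:lip}:
\begin{align*}
\E|Z_{l+1}|_2^2-\E|Z_l|_2^2&\le\frac kL+\frac CL\,\E\Bigl[|Z_l|_2\Bigl(1+|V|_2+\sqrt{D(\tau_{Z_l}\|\rho_H)}\Bigr)\Bigr]\\
&\le\frac1L\Bigl(\E|Z_l|_2^2+C(|V|_2^2+\Gamma)\Bigr).
\end{align*}
Iterate over the $L$ steps and use $(1+1/L)^L\le e$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:efficient}}

Set $\gamma=c_3/(2C_3)$ and $\zeta=c_3/16$, and let $A\ge1$ be a constant fixed below. The algorithm starts from any $K\in\cH$, with $r^2=4dM^2n$. While $r^2>A(k\log n+\Delta)$, it repeats the following steps.
\begin{enumerate}
\item Run a round at $K$ on the system, in its current state.
\item Round the $k$ coordinates of $Z_L$ to the nearest multiples of $\zeta r/\sqrt k$, obtaining $\tilde Z$. Discard the rest of the record.
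\item Replace $K$ by the projection of $K-\gamma\tilde Z$ onto $\cH$, and $r^2$ by $(1-\gamma c_3/2)r^2$.
\end{enumerate}
It then outputs $K$. The values of $r$ are deterministic, and there are at most $C\log n$ rounds.

\paragraph{Accuracy.}
Let $\tau_m$ be the state after $m$ rounds, conditioned on the values of $\tilde Z$ so far. We show by induction that, after $m$ rounds,
\[
\E|K-H|_2^2\le r^2,\qquad\E D(\tau_m\|\rho_H)\le\Delta+C_4mk,
\]
where $C_4$ does not depend on $A$. Both bounds hold initially.

Suppose that they hold at the start of a round. Then $\E\Gamma\le\Delta+C(C_4+1)k\log n$, and we choose $A$ so large that $\E\Gamma\le c_3r^2/(12C_3)$. Projection onto $\cH$ does not increase the distance to $H$, and $|\tilde Z-Z_L|_2\le\zeta r$. Apply Lemma~\ref{lem:round}(b) conditionally on the past. The new guess $K'$ satisfies
\begin{align*}
\E|K'-H|_2^2&\le\E\bigl[|V|_2^2-2\gamma V\cdot Z_L+2\gamma^2|Z_L|_2^2\bigr]+4\gamma\zeta r^2\\
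&\le(1-\gamma c_3)r^2+3\gamma C_3\,\E\Gamma+4\gamma\zeta r^2\le(1-\gamma c_3/2)r^2 .
\end{align*}
This is the first bound.

For the second, write $\tilde Z=(\zeta r/\sqrt k)\sum_jz_jW_j$ with $z\in\mathbb Z^k$. Since $\E|Z_L|_2^2\le2C_3r^2$, we have $\E\|z\|_2^2\le(4C_3/\zeta^2+2)k$. Every distribution on $\mathbb Z^k$ satisfies $\Ent(z)\le k+\E\|z\|_2^2$, by comparison with the law proportional to $e^{-\|z\|_2^2}$. By Lemma~\ref{lem:round}(a), the round therefore adds at most $C_4k$ to the expected relative entropy, where $C_4$ does not involve $A$. This completes the induction. At termination, $\E|K-H|_2^2\le A(k\log n+\Delta)$.

\paragraph{Running time.}
The algorithm makes $O(kn^2\log n)$ measurements. Each uses one ancilla qubit and controlled applications of $e^{\pm iG_j/(2n)}$. Suppose that a Hermitian operator is a linear combination of polynomially many unitaries, with polynomially bounded coefficients and polynomial-size circuits. Then its evolution for polynomial time can be implemented in polynomial time, to any inverse-polynomial error~\cite{BCCKS15}. This applies to $K$, and so $e^{isK}$ has an efficient circuit. Truncating the Gaussian integrals~\eqref{eq:gauss} and replacing all integrals by Riemann sums writes $G_j$ in the same form, up to inverse-polynomial error. The unitaries are products of Pauli strings and operators $e^{isK}$. We choose the precision so that the law of the output changes by at most $1/n$ in total variation. Since $\cH$ has squared diameter $O(n)$, this adds $O(1)$ to the expected squared error.\qed

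\section{The Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By the replica map in the proof of Corollary~\ref{cor:multi}, it suffices to treat $\ell=1$.

We first bound the information in one copy. Color the terms with $g=d^2$ colors so that terms of equal color have disjoint supports. By convexity of $F$ and $\log\cosh u\le u^2/2$,
\[
0\le F(H)-F(0)\le\frac1g\sum_P\log\cosh(gh_P)\le\frac g2|H|_2^2 .
\]
The convex function $f(s)=F(sH)-F(0)$ then gives $D(\rho_H\|\rho_0)=f'(1)-f(1)\le f(2)\le2g|H|_2^2$.

Next we build a packing. Let $\xi$ be a standard Gaussian vector in $\cV$. Its coefficients have variances $s_P\le1$ with $\sum_Ps_P=k$. \v Sid\'ak's inequality~\cite{Sid67} states that a centered Gaussian vector lies in a symmetric box with probability at least the product of the marginal probabilities. Hence
\[
\Pr[|\xi|_\infty\le2]\ge\prod_P(1-s_P/4)\ge e^{-k/2}.
\]
Also $\Pr[|\xi|_2^2>16k]\le2^{k/2}e^{-4k}\le e^{-3k}$. So the set $\{|\xi|_\infty\le2,\ |\xi|_2^2\le16k\}$ has Gaussian measure at least $e^{-k}$. A ball of radius $c\sqrt k$ has measure at most $(ec^2)^{k/2}\le e^{-3k}$ for small $c$. The set therefore contains at least $e^{2k}$ points at mutual distance at least $c\sqrt k$.

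Scale these points by $(128g)^{-1/2}$. They now lie in $\cH$, are $c_d\sqrt k$-separated, and satisfy $D(\rho_H\|\rho_0)\le k/4$. By Holevo's bound, any measurement reveals at most $k/4$ nats about a uniformly random one of them. By Fano's inequality, it is misidentified with probability at least $1-(k/4+\log2)/(2k)\ge1/2$. An estimate within half the separation would identify it, which proves the theorem.
\end{proof}

\appendix
\section{Technical Proofs}\label{sec:technical}

\subsection{Proof of Lemma~\ref{lem:faithful}}

Let $H_0$ be the average of $PHP$ over all Pauli strings on $S$, including the identity. It acts trivially on $S$, and $\|H-H_0\|\le b$. Take a unit vector $\psi$ on $S$ and an eigenbasis $u_j$ of $H_0$ on the other qubits. Jensen's inequality, applied to each vector $\psi\otimes u_j$, gives
\[
\sum_j\langle\psi\otimes u_j,e^{-H}\psi\otimes u_j\rangle\ge e^{-b}2^{-|S|}\tr e^{-H_0}\ge\theta\tr e^{-H}.
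\]
So the marginal of $\rho_H$ on $S$ is at least $\theta I$, which is the first claim. Let $m=\omega_H(O^\dagger O)$. The first moment of $\mu_O$ is $\omega_H(O^\dagger[H,O])\le\sqrt m\,b\|O\|\le mb/\sqrt\theta$. Jensen's inequality gives $\int e^{-a\nu}d\mu_O\ge me^{-b/\sqrt\theta}$.\qed

\subsection{Proof of Lemma~\ref{lem:nested}}

A string on $s$ qubits overlaps at most $ds$ terms of $V$. Each commutator is a multiple, of modulus at most $2M$, of a string on at most $s+d$ qubits. Hence
\[
\|\ad_V^mP\|\le\prod_{j=0}^{m-1}2Md^2(3+j)\le(6d^2M)^mm!.
\]
Next, $\ad_V^2H=\sum v_Pv_Qh_R[P,[Q,R]]$, where only triples with connected supports contribute. Each term belongs to at most $C$ such triples, and $|v_Pv_Q|\le(v_P^2+v_Q^2)/2$. So $\ad_V^2H$ is a combination of strings on at most $3d$ qubits whose coefficients have total modulus at most $CM|V|_2^2$. Apply the first bound to each string.\qed

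\subsection{Proof of Lemma~\ref{lem:local}}

For (a) and (b) it suffices to consider $Y$ supported on $B(i,r)$.

(a) The operator $[H,Y]$ is supported on $B(i,r+1)$ and has norm at most $2dMg^r\|Y\|$.

(b) Let $\partial_jX$ be the maximum of $\|[\sigma,X]\|$ over the three Pauli operators on qubit $j$. By the Leibniz rule, $\|[P,X]\|\le\sum_{l\in P}\partial_lX$, where we identify a string with its support. Take $t\ge0$; the other case is symmetric. We have $\|[\sigma,\alpha^H_tY]\|=\|[\alpha^H_{-t}\sigma,Y]\|$. Differentiating $\alpha^H_{-t}\sigma$ gives
\[
\partial_j(\alpha^H_tY)\le\partial_jY+2M\sum_{P\in\cP:\,j\in P}\ \sum_{l\in P}\int_0^t\partial_l(\alpha^H_sY)\,ds .
\]
Let $u(t)=\sum_jg^{(p+1)\mathrm{dist}(i,j)}\partial_j(\alpha^H_tY)$, summed over the connected component of $i$. Then $u(t)\le u(0)+2Mg^{p+2}\int_0^tu$, and $u(0)\le2g^{(p+2)r}\|Y\|$. By Gr\"onwall's inequality, $u(t)\le2e^{CMt}g^{(p+2)r}\|Y\|$.

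Averaging $X$ over Pauli conjugations on qubit $j$ is a contraction and moves $X$ by at most $\partial_jX$. Let $X^{(s)}$ be $\alpha^H_tY$ averaged in this way over all qubits outside $B(i,s)$. It is supported on $B(i,s)$, and $\|X^{(s)}-X^{(s-1)}\|\le g^{-(p+1)s}u(t)$ for $s\ge1$. Summing the telescoping series gives $\|\alpha^H_tY\|_{i,p}\le\|Y\|+u(t)$.

(c) Write $X=\sum_jX_j$, $x_j=\|X_j\|_{j,2}$ and $y_i=\|Y_i\|_{i,2}$. In optimal decompositions, the parts of radii $r$ and $s$ have norms at most $g^{-2r}x_j$ and $g^{-2s}y_i$. They commute unless $\mathrm{dist}(i,j)\le r+s$, and the $0$--$1$ matrix of such pairs has operator norm at most $g^{r+s}$. Since $g\ge4$,
\[
\sum_i\|[Y_i,X]\|\le2\sum_{r,s\ge0}g^{-(r+s)}\|x\|_2\|y\|_2\le4\|x\|_2\|y\|_2 .
\]
Taking the infimum over decompositions of $X$ completes the proof.\qed

\end{document}
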